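\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ac}{\mathring{A}}
\newcommand{\dmu}{\,d\mu}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CD}{\mathcal{D}}

\title{Immersed spheres of constant mean curvature in asymptotically flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Hopf's uniqueness theorem for spheres of constant mean curvature fails in every asymptotically flat three-manifold with nonzero mass. For each small value of the mean curvature there is a second immersed sphere besides the nearly centered round one. No symmetry and no sign of the scalar curvature is assumed. In the Schwarzschild manifold the new spheres have self-intersections, so embeddedness cannot be replaced by genus zero in Brendle's theorem. We also find the sharp energy threshold below which Hopf's theorem remains true there.
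\end{abstract}

\section*{Introduction}

This paper concerns immersed spheres $\Sigma$ in a Riemannian three-manifold $(M,g)$ which solve the equation
\[
H=\mathrm{const},
\]
where the mean curvature $H$ is the sum of the principal curvatures. Hopf \cite{Hopf} proved that every such sphere in $\R^3$ is round. The \emph{Hopf problem} for $(M,g)$ asks whether two immersed spheres with the same constant mean curvature are always congruent under an isometry of $M$. In homogeneous three-manifolds the answer is yes. This goes back to Abresch and Rosenberg \cite{AR} and was completed by Meeks, Mira, P\'erez and Ros \cite{MMPR}. Here we settle the problem for asymptotically flat manifolds with nonzero mass, where the answer is always no.

Such manifolds have an obvious candidate for the unique sphere. Huisken and Yau \cite{HY} foliated asymptotically Schwarzschild ends of positive mass by spheres of constant mean curvature, and Nerz \cite{Nerz} and Eichmair and Koerber \cite{EK} extended this to general asymptotics. The leaves have been characterized in two ways. Under various hypotheses they are the only large \emph{stable} solutions that enclose the center \cite{HY,QT,EK}, and in scalar-flat asymptotically Schwarzschild manifolds the enclosing condition can be dropped \cite{CE}. In the Schwarzschild manifold itself, Brendle \cite{Brendle} showed that the centered spheres are the only closed \emph{embedded} solutions.

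These are the analogues of the theorems of Barbosa--do Carmo and of Alexandrov. To our knowledge, the analogue of Hopf's theorem has remained open even in the Schwarzschild manifold. Alencar and Silva Neto \cite{AS} obtained results of Hopf type there under an additional differential inequality.

The known examples of non-uniqueness use specially constructed metrics. Brendle and Eichmair \cite{BE} found perturbations of the Schwarzschild metric with large outlying stable spheres, and the metrics of Carlotto and Schoen \cite{CS} contain Euclidean half-spaces. Closest to our work is that of Ma \cite{Ma}, who used ODE methods to construct unstable spheres with small necks in suitable symmetric perturbations of the Schwarzschild metric. We show that no special choice of metric is needed.

We work with smooth metrics $g$ on $\{x\in\R^3:|x|>1\}$ whose scalar curvature $\Sc$ is integrable and which satisfy
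\[
\sum_{j=0}^3|x|^{j}\,|\partial^j(g-\delta)|\le C|x|^{-\tau}
\qquad\text{for some }\tau>\tfrac12 .
\]
We call these metrics \emph{asymptotically flat} and write $m$ for their ADM mass. We denote the coordinate sphere of radius $r$ and center $c$ by $S_r(c)$, and the traceless second fundamental form by $\Ac$.

\begin{mainthm}\label{thm:main}
Let $g$ be asymptotically flat with $m\ne0$. There is $H_0>0$ such that for every $H\in(0,H_0)$ there are two immersed spheres $\Sigma_H^0$ and $\Sigma_H^1$ of constant mean curvature $H$, and a unit vector $e=e(H)$, with the following properties. Here $\lambda=2/H$, and $o(1)$ refers to $H\to0$.

The surface $\lambda^{-1}\Sigma^0_H$ is a graph over $S_1(0)$ with $C^1$-norm $o(1)$. Moreover, one of the following holds.
\begin{enumerate}
\item[(i)] $\lambda^{-1}\Sigma^1_H$ is a graph over $S_1(2e)$ with $C^1$-norm $o(1)$.
\item[(ii)] $\lambda^{-1}\Sigma^1_H$ has Hausdorff distance $o(1)$ from $S_1(0)\cup S_1(2e)$, it is homologous to $S_1(0)$ in $\R^3\setminus\{0\}$, and
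\[
\int_{\Sigma_H^1}H^2\dmu=32\pi+o(1),\qquad
\int_{\Sigma_H^1}|\Ac|^2\dmu=8\pi+o(1).
\]
\end{enumerate}
\end{mainthm}

The sphere $\Sigma^0_H$ is the familiar one from \cite{HY,Nerz,EK}. The new assertion is the existence of $\Sigma_H^1$. Together with the positive mass theorem, it turns Hopf's theorem into a characterization of Euclidean space.

\begin{maincor}\label{cor:rigid}
Let $(M,g)$ be a complete connected three-manifold without boundary which has one end, is asymptotically flat, and has $\Sc\ge0$. If any two immersed spheres in $M$ with the same constant mean curvature are congruent, then $M$ is isometric to $\R^3$.
\end{maincor}

We do not decide which alternative of theorem~\ref{thm:main} holds for a general metric. In the Schwarzschild manifold it is the second, and there we can say when uniqueness breaks down. Stability always refers to volume preserving variations.

\begin{mainthm}\label{thm:schwarzschild}
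Let $m>0$, $M=\{|x|>m/2\}$ and $g=(1+\frac{m}{2|x|})^4\delta$.
\begin{enumerate}
\item[(a)] For every sufficiently small $H>0$ there is an immersed sphere of constant mean curvature $H$ in $M$ which is homologous to the horizon and is not embedded. Along these spheres $\int|\Ac|^2\dmu\to8\pi$ as $H\to0$.
\item[(b)] An immersed sphere of constant mean curvature in $M$ which is stable, or which satisfies $\int|\Ac|^2\dmu<8\pi$, is a centered coordinate sphere.
\end{enumerate}
In particular, the constant $8\pi$ in (b) is optimal.
\end{mainthm}

Our starting point is the position estimate of Lamm, Metzger and Schulze \cite{LMS} for surfaces of Willmore type. They test the equation with a translation, use conformal invariance and the Pohozaev identity for the Einstein tensor to dispose of the large terms, and are left with a force, due to the mass, that pulls the surface back to the center. They use this force to prove uniqueness. We use it to hold a second sphere in place. A nearly centered sphere is joined to an outlying one by a small neck, whose signed size is adjusted to cancel the radial force on the outlying sphere. A small displacement of the inner sphere absorbs the reaction. What is left is a tangent vector field on the sphere of attaching directions, and this field must have a zero. So we need to know nothing about the force on the outlying sphere except that it is small compared to the mass.

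Gluing with necks of either sign subject to a balancing condition goes back to Kapouleas \cite{Kap}, and the flux through a neck to Korevaar, Kusner and Solomon \cite{KKS}. Our linear analysis follows the weighted methods used for connected sums by Mazzeo, Pacard and Pollack \cite{MPP}. Butscher and Mazzeo \cite{BM} balanced necks between small spheres against the gradient of the scalar curvature. The force on an enclosing round sphere was computed, by a different method, in \cite{EK}.

Section~\ref{sec:prelim} collects geometric identities and describes the Euclidean model surfaces. In section~\ref{sec:perturb} we place these surfaces in the asymptotic region and expand the mean curvature of nearby graphs. Section~\ref{sec:position} contains the position estimates. In section~\ref{sec:linear} we invert the linearized operator modulo translations and solve the equation up to six parameters, continuously in the neck size even where it vanishes. The theorems are proved in section~\ref{sec:existence}.

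\section{Preliminaries}\label{sec:prelim}

\subsection{Geometric equations}

Let $\Sigma$ be an immersed surface with unit normal $\nu$, second fundamental form $A(X,Y)=g(\nabla_X\nu,Y)$ and mean curvature $H=\operatorname{tr}A$. Euclidean quantities carry a bar. Let $G=\Rc-\frac12\Sc\, g$ be the Einstein tensor. If $\Sigma$ is a sphere, the Gauss equation and the Gauss--Bonnet theorem give
\begin{equation}\label{eq:gauss}
\int_\Sigma\tfrac14H^2-\tfrac12|\Ac|^2-G(\nu,\nu)\dmu=4\pi .
\end{equation}
The Codazzi equation reads $\dv_\Sigma\Ac=\frac12\nabla H+G(\nu,\cdot)^T$. Hence, if $\Sigma$ is closed, $X$ is tangent to $\Sigma$ and $h$ is any constant,
\begin{equation}\label{eq:codazzi}
\int_\Sigma G(X,\nu)\dmu=\int_\Sigma-\la\Ac,\nabla^\Sigma X\ra+\tfrac12(H-h)\dv_\Sigma X\dmu .
\end{equation}
If $\Sigma$ is compact with boundary and $n$ is its outward conormal, the first variation formula for an arbitrary vector field $X$ is
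\begin{equation}\label{eq:first}
\int_\Sigma H\,g(X,\nu)\dmu=\int_\Sigma\dv_\Sigma X\dmu-\int_{\partial\Sigma}g(X,n)\,ds .
\end{equation}
Finally, let $\CD X$ be the traceless part of $\mathcal L_Xg$. Since $G$ is divergence free, on a bounded domain $\Omega$ with outward normal $\nu$ we have the Pohozaev identity
\begin{equation}\label{eq:pohozaev}
\int_{\partial\Omega}G(X,\nu)\dmu=\int_\Omega\tfrac12\la G,\CD X\ra-\tfrac16\Sc\,\dv X\,dV .
\end{equation}

\subsection{Asymptotically flat manifolds}

Fix an asymptotically flat metric $g$. Decreasing $\tau$ if necessary, we assume $\frac12<\tau<1$. The mass can be computed from the Einstein tensor \cite{MT,Herzlich}:
\begin{equation}\label{eq:mass}
\lim_{r\to\infty}\int_{S_r(0)}G(x,\nu)\dmu=-8\pi m .
\end{equation}
For large $\lambda$ let $g_\lambda=g_{ij}(\lambda x)\,dx^idx^j$. A surface $\Sigma$ has mean curvature $2$ for $g_\lambda$ exactly when $\lambda\Sigma$ has mean curvature $2/\lambda$ for $g$. Put $\eta=\lambda^{-\tau}$. Then
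\begin{equation}\label{eq:scaled}
\|g_\lambda-\delta\|_{C^3(\{|x|\ge1/4\})}\le C\eta,\qquad
\int_{\{|x|\ge1/4\}}|\Sc_{g_\lambda}|\,dV_{g_\lambda}=o(\lambda^{-1}),
\end{equation}
and the bounds on $\tau$ give
\begin{equation}\label{eq:eta}
\eta^2=o(\lambda^{-1}),\qquad \lambda^{-1}\log\lambda=o(\eta).
\end{equation}
From now on, geometric quantities refer to $g_\lambda$ unless stated otherwise. Constants are independent of $\lambda$. All error terms refer to $\lambda\to\infty$ and are uniform in the remaining parameters.

\subsection{Connected sums of spheres in Euclidean space}

Fix a unit vector $e$. For $y\in\R^3$ let $z=\la y,e\ra$ and let $\rho$ be the distance from $y$ to the axis $\R e$. For small $\eps\ne0$ put $s(\rho)=\rho+\eps/\rho$, and let $\rho_\eps=|\eps|(1+O(\eps))$ be the smallest positive number with $|s(\rho_\eps)|=1$. Define
\[
u_\eps(\rho)=\int_{\rho_\eps}^{\rho}\frac{s(t)}{\sqrt{1-s(t)^2}}\,dt
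\qquad(\rho_\eps\le\rho\le\tfrac12),
\qquad u_0(\rho)=1-\sqrt{1-\rho^2}.
\]
The graphs $z=\pm u_\eps(\rho)$, with normal $\bar\nu=s\,\partial_\rho\mp\sqrt{1-s^2}\,e$, have principal curvatures $1+\eps/\rho^2$ and $1-\eps/\rho^2$. They join smoothly along the \emph{waist} $\Gamma=\{z=0,\ \rho=\rho_\eps\}$ and form a piece of a Delaunay surface with $\bar H=2$. It is an unduloid if $\eps>0$ and a nodoid if $\eps<0$.

For $2|\eps|\le\rho\le\frac12$ we have $|s|\le\frac23$, and so $|u_\eps'-u_0'|\le C|\eps|/\rho$. Thus
\[
t_\eps:=(u_\eps-u_0)(\tfrac12)=O\big(|\eps|\log|\eps|^{-1}\big),
\]
and $u_\eps-u_0-t_\eps$ is $O(\eps)$ with all derivatives on $[\frac14,\frac12]$. On this interval we use a fixed cutoff function to pass from $u_\eps$ to $u_0+t_\eps$. We then complete the graph by the rest of the sphere $S_1((1+t_\eps)e)$.

Call the resulting disk $\Sigma^+_{e,\eps}$, and let $\Sigma^-_{e,\eps}$ be its mirror image in $\{z=0\}$. Gluing the two along $\Gamma$ gives an immersed sphere $\Sigma_{e,\eps}$. For $\eps=0$ we let $\Sigma_{e,0}$ be the \emph{disjoint} union of the punctured spheres $\Sigma^\pm_{e,0}=S_1(\pm e)\setminus\{0\}$. We use $\rho$ as a weight on $\Sigma_{e,\eps}$, redefining it to be $\frac12$ outside the two graphs.

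\begin{lemma}\label{lem:model}
The following hold uniformly for small $|\eps|$.
\begin{enumerate}
\item[(a)] There is $c>0$ such that the intrinsic ball of radius $c\rho(y)$ about any $y\in\Sigma_{e,\eps}$, dilated by $\rho(y)^{-1}$, is a graph with bounded derivatives of all orders, and $\rho$ is comparable to $\rho(y)$ on this ball. Moreover $|y|\le C\rho(y)$, the set $\{\rho\le t\}$ has area at most $Ct^2$, and $\int\rho^{-1}d\bar\mu\le C$.
\item[(b)] $\bar H-2$ vanishes where $\rho\le\frac14$ and is $O(\eps)$ in $C^1$.
\item[(c)] The part of $\Sigma^\pm_{e,\eps}$ where $\rho\ge2|\eps|$ is the image of the corresponding part of $S_1(\pm e)$ under a map which moves points by at most $C|\eps|\log|\eps|^{-1}$, and changes the normal and the area element by at most $C|\eps|/\rho$.
\item[(d)] Let $\eps_n\to0$. If $\eps_n\ne0$, then $|\eps_n|^{-1}\Sigma_{e,\eps_n}$ converges locally smoothly to a catenoid with waist radius one. If $\rho_n\to0$ and $\eps_n/\rho_n\to0$, then each of the surfaces $\rho_n^{-1}\Sigma^\pm_{e,\eps_n}$ converges to the plane $\{z=0\}$, locally smoothly away from the origin.
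\end{enumerate}
\end{lemma}

\begin{proof}
Parts (b) and (c) follow from the construction, using vertical projection on the graphs and translation by $\pm t_\eps e$ elsewhere. Near its waist, $|\eps|^{-1}\Sigma_{e,\eps}$ solves the ODE for surfaces of revolution with mean curvature $2|\eps|$. Its initial data at the waist converge to those of the catenoid, which proves the first part of (d). Together with the bound for $u'_\eps-u_0'$, this gives
\[
|u_\eps(\rho)|\le C\big(\rho^2+|\eps|\log(2\rho/|\eps|)\big).
\]
The second part of (d) and part (a) follow from this inequality and the explicit formula for $u_\eps'$.
\end{proof}

For a function $w$ on $\Sigma_{e,\eps}$ we define
\[
\|w\|_{k,\beta}=\sup_y\,\rho(y)^{-\beta}\|w\|_{C^{k,1/2}(B_y)},
\]
where $B_y$ is the dilated ball from lemma~\ref{lem:model}(a). We only need the norms $\|\cdot\|_{2,3/2}$ and $\|\cdot\|_{0,-1/2}$.

\section{Variation of the mean curvature}\label{sec:perturb}

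In this section we place the model surfaces in the asymptotic region. The parameter space is
\[
\CP=\big\{p=(\xi,e,\eps):\ |\xi|\le\tfrac12,\ e\in S^2,\ |\eps|\le\lambda^{-1}\big\}.
\]
Given $p\in\CP$, let $P=\xi+e$, let $g_\lambda(P)$ be the coefficient matrix of $g_\lambda$ at $P$, and set
\[
\Phi_p(y)=P+g_\lambda(P)^{-1/2}\,y .
\]
On bounded sets, $\Phi_p$ differs from the translation by $P$ by $O(\eta)$. So the two halves of $\Phi_p(\Sigma_{e,\eps})$ are close to the spheres
\[
S^-=S_1(\xi)\qquad\text{and}\qquad S^+=S_1(\xi+2e),
\]
both of which lie in $\{|x|\ge\frac12\}$. In a fixed neighborhood of $\Sigma_{e,\eps}$, the metric $\hat g=\Phi_p^*g_\lambda$ satisfies
\begin{equation}\label{eq:ghat}
\|\hat g-\delta\|_{C^3}\le C\eta,\qquad \hat g(0)=\delta .
\end{equation}
The second property keeps the mean curvature of the neck bounded, however small $\eps$ is.

For a function $w$ on $\Sigma_{e,\eps}$, let $\Sigma(p,w)$ be the surface parametrized by $y\mapsto\Phi_p(y+w(y)\bar\nu(y))$, with halves $\Sigma^\pm(p,w)$. Let $\CH_p(w)$ be its mean curvature, viewed as a function on $\Sigma_{e,\eps}$. Let $L=-\bar\Delta-|\bar A|^2$ be the Euclidean Jacobi operator of $\Sigma_{e,\eps}$.

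\begin{lemma}\label{lem:expansion}
There are $\kappa>0$ and $C$ such that the following holds for large $\lambda$, all $p\in\CP$, and all functions with $\|\cdot\|_{2,3/2}\le\kappa$. The surface $\Sigma(p,w)$ is immersed, and
\[
\CH_p(w)=2+Lw+N_p(w),
\]
where $\|N_p(0)\|_{0,-1/2}\le C\eta$ and
\[
\|N_p(w_1)-N_p(w_2)\|_{0,-1/2}\le C\big(\eta+\|w_1\|_{2,3/2}+\|w_2\|_{2,3/2}\big)\|w_1-w_2\|_{2,3/2}.
\]
\end{lemma}

\begin{proof}
Fix $y$ and dilate by $\rho^{-1}$, where $\rho=\rho(y)$. The surface becomes the bounded graph $B_y$, and the graph function becomes $\tilde w=w/\rho$, with
\[
\|\tilde w\|_{C^{2,1/2}(B_y)}\le\rho^{1/2}\|w\|_{2,3/2}.
\]
By \eqref{eq:ghat} and $|y|\le C\rho$, the dilated metric $\tilde g$ satisfies $\|\tilde g-\delta\|_{C^3}\le C\eta\rho$ near $B_y$. In particular the graph is immersed if $\kappa$ is small.

We have $\rho\,\CH_p(w)=\tilde\CH(\tilde g,\tilde w)$, where $\tilde\CH$ is the mean curvature operator for normal graphs over $B_y$. It is a smooth function of the $2$-jet of $\tilde w$ and of the $1$-jet of $\tilde g$ along the graph. Hence $\tilde\CH(\tilde g,0)-\tilde\CH(\delta,0)=O(\eta\rho)$ in $C^{0,1/2}$. With lemma~\ref{lem:model}(b) and $|\eps|\le\eta$, this gives the bound for $N_p(0)$.

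Likewise, the derivatives of $\tilde\CH$ with respect to $\tilde w$ at $(\tilde g,\tilde w)$ and at $(\delta,0)$ differ by at most $C(\eta+\|w\|_{2,3/2})$ as operators from $C^{2,1/2}$ to $C^{0,1/2}$. The derivative at $(\delta,0)$ is the dilated operator $L$. Integrating along the segment from $\tilde w_2$ to $\tilde w_1$ and dividing by $\rho$ gives the Lipschitz bound.
\end{proof}

\section{Position estimates}\label{sec:position}

We now test the equation $H=2$ with translations, separately on each half of $\Sigma(p,w)$. Define vectors $F^\pm\in\R^3$ by
\begin{equation}\label{eq:force}
\la F^\pm,b\ra=\int_{\Sigma^\pm(p,w)}(H-2)\,g_\lambda(b,\nu)\dmu\qquad\text{for all }b\in\R^3 .
\end{equation}
The result of this section is the following.

\begin{theorem}\label{thm:position}
Fix $K>0$. If $p=(\xi,e,\eps)\in\CP$ with $\eps\neq0$, and $\|w\|_{2,3/2}\le K\eta$, then
\[
F^-=\frac{8\pi m}{\lambda}\,\xi-2\pi\eps\,e+o(\lambda^{-1}),\qquad
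F^+=2\pi\eps\,e+o(\lambda^{-1}).
\]
\end{theorem}

A direct estimate of the contribution of the metric only gives $O(\eta)$, which is much larger than $\lambda^{-1}$. We first separate the neck from the two spheres, and then use the Pohozaev identity to see the cancellation on each sphere. Throughout, $b$ is a unit vector.

\subsection{Splitting}

For a coordinate sphere $S=S_1(c)$, define $F(c)\in\R^3$ by
\[
\la F(c),b\ra=\int_S(H-2)\,g_\lambda(b,\nu)\dmu .
\]

\begin{lemma}\label{lem:split}
Under the assumptions of theorem~\ref{thm:position},
\[
F^-=F(\xi)-2\pi\eps\,e+O(\eta^2),\qquad F^+=F(\xi+2e)+2\pi\eps\,e+O(\eta^2).
\]
\end{lemma}

\begin{proof}
On any oriented surface we have $g_\lambda(b,\nu)\dmu=\sqrt{\det g_\lambda}\,\la b,\bar\nu\ra\,d\bar\mu$, where the bars refer to the Euclidean geometry of that surface. Set
\[
\Theta=(\dv_\Sigma b)\frac{d\mu}{d\bar\mu}-2\big(\sqrt{\det g_\lambda}-1\big)\la b,\bar\nu\ra .
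\]
This depends only on the point $x$ and on the normal $\bar\nu$. By \eqref{eq:scaled}, $\Theta$ and its first derivatives in $(x,\bar\nu)$ are $O(\eta)$. For a compact surface $\Sigma$, formula \eqref{eq:first} gives
\begin{equation}\label{eq:split}
\int_\Sigma(H-2)g_\lambda(b,\nu)\dmu
=\int_\Sigma\Theta\,d\bar\mu-2\int_\Sigma\la b,\bar\nu\ra\,d\bar\mu-\int_{\partial\Sigma}g_\lambda(b,n)\,ds .
\end{equation}
For $\Sigma=S^\pm$ the last two terms vanish.

Now let $\Sigma=\Sigma^\pm(p,w)$. Its boundary has length $O(\eps)$, so the middle term is $O(\eps^2)$ by Stokes' theorem. The waist of the model has length $2\pi\rho_\eps$, and the outward conormal of $\Sigma^\pm_{e,\eps}$ along it is $\mp\operatorname{sgn}(\eps)\,e$. Passing to $\Sigma(p,w)$ and to the metric $g_\lambda$ changes both by a relative error $O(\eta)$. Thus
\[
-\int_{\partial\Sigma}g_\lambda(b,n)\,ds=\pm2\pi\eps\la b,e\ra+O(\eta|\eps|).
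\]

It remains to compare the integrals of $\Theta$ over $\Sigma^\pm(p,w)$ and over $S^\pm$. The parts with $\rho\le\eta^{1/2}$ have area $O(\eta)$ and contribute $O(\eta^2)$. On the rest we use lemma~\ref{lem:model}(c), \eqref{eq:eta} and the bound for $w$. Corresponding points differ by $O(\eta)$, and the normals and area elements differ by $O(\eta+|\eps|/\rho)$. Since $\int\rho^{-1}d\bar\mu\le C$ and $|\eps|\le\eta$, the two integrals differ by $O(\eta^2)$.
\end{proof}

\subsection{The Pohozaev identity}

The next lemma extends the computation of \cite{LMS} for translations to all conformal Killing fields of the Euclidean metric. Such a field has the form
\[
X=X_0+\sigma x+X_{\mathrm{rot}}+X_2 ,
\]
where $X_0$ is constant, $\sigma\in\R$, $X_{\mathrm{rot}}$ is a rotation field about the origin, and $X_2$ is homogeneous of degree two. Note that $3\sigma$ is the Euclidean divergence of $X$ at the origin.

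\begin{lemma}\label{lem:flux}
Uniformly for $X$ in a bounded set of Euclidean conformal Killing fields,
\[
\int_{S_1(c)}G(X,\nu)\dmu=
\begin{cases}
-8\pi m\sigma\lambda^{-1}+o(\lambda^{-1})&\text{if }|c|\le\frac12,\\
o(\lambda^{-1})&\text{if }\frac32\le|c|\le\frac52 .
\end{cases}
\]
\end{lemma}

\begin{proof}
On $\{\frac12\le|x|\le4\}$ we have $|G|+|\CD X|\le C\eta$ and $|\dv X|\le C$. By \eqref{eq:scaled} and \eqref{eq:eta}, the right hand side of \eqref{eq:pohozaev} is $o(\lambda^{-1})$ for every domain in this region. This proves the second case. In the first case it allows us to replace $S_1(c)$ by $S_2(0)$, and we treat the four parts of $X$ in turn.

The field $X_{\mathrm{rot}}$ is tangent to $S_2(0)$ and is a Killing field of the round metric. So $\Ac$, $H-1$ and the symmetric part of $\nabla^\Sigma X_{\mathrm{rot}}$ are all $O(\eta)$. By \eqref{eq:codazzi} with $h=1$, its flux is $O(\eta^2)$.

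If $X_j$ is homogeneous of degree $j$, its flux through $S_2(0)$ for $g_\lambda$ is $\lambda^{-j}$ times its flux through $S_{2\lambda}(0)$ for the original metric $g$. For the field $\sigma x$, formula \eqref{eq:mass} therefore gives $-8\pi m\sigma\lambda^{-1}+o(\lambda^{-1})$.

For the two remaining fields we work with $g$, and write $r=|x|$. Then
\[
|G|\le Cr^{-2-\tau},\quad |\CD X_j|\le Cr^{j-1-\tau},\quad |\dv X_0|\le Cr^{-1-\tau},\quad |\dv X_2|\le Cr .
\]
The flux of $X_0$ through $S_r(0)$ tends to zero as $r\to\infty$. Applying \eqref{eq:pohozaev} outside $S_{2\lambda}(0)$, where the integrand is $O(r^{-3-2\tau})$, we find that its flux through $S_{2\lambda}(0)$ is $O(\lambda^{-2\tau})=o(\lambda^{-1})$.

For $X_2$ we apply \eqref{eq:pohozaev} on $\{2\le r\le2\lambda\}$. Its flux through $S_{2\lambda}(0)$ is bounded by
\[
C+C\lambda^{2-2\tau}+C\int_{\{2\le r\le2\lambda\}}r\,|\Sc|\,dV .
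\]
This is $o(\lambda)$, because $\tau>\frac12$ and $\Sc$ is integrable. Multiplying by $\lambda^{-2}$ completes the proof.
\end{proof}

\subsection{The force on a coordinate sphere}

\begin{lemma}\label{lem:sphere}
We have $F(c)=8\pi m\lambda^{-1}c+o(\lambda^{-1})$ for $|c|\le\frac12$, and $F(c)=o(\lambda^{-1})$ for $\frac32\le|c|\le\frac52$.
\end{lemma}

\begin{proof}
With $y=x-c$, consider the Euclidean conformal Killing field
\[
X=\tfrac12(1+|y|^2)\,b-\la b,y\ra\,y .
\]
Its Euclidean divergence is $-3\la b,y\ra$, so $\sigma=\la b,c\ra$. On $S=S_1(c)$ it equals the tangential part $b-\la b,y\ra y$ of $b$. This is a conformal Killing field of the round metric with divergence $-2\la b,y\ra$.

For the metric $g_\lambda$ it follows that $\Ac$, $H-2$, the traceless symmetric part of $\nabla^SX$, and $\dv_SX+2g_\lambda(b,\nu)$ are all $O(\eta)$. Hence \eqref{eq:codazzi} with $h=2$ gives
\[
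\int_SG(X,\nu)\dmu=-\la F(c),b\ra+O(\eta^2),
\]
and the claim follows from lemma~\ref{lem:flux}.
\end{proof}

Theorem~\ref{thm:position} now follows from lemma~\ref{lem:split}, lemma~\ref{lem:sphere} and \eqref{eq:eta}.

\section{Estimates for the linearized operator}\label{sec:linear}

In this section we solve $\CH_p(w)=2$ up to an error in a six dimensional space.

\subsection{Invertibility modulo translations}

Fix a smooth function $\chi_0\ge0$ on $\R$, supported in $(\frac12,\infty)$, with $\chi_0(1)>0$. On $\Sigma^\pm_{e,\eps}$ put $\chi=\chi_0(\pm\la\bar\nu,e\ra)$. This function is supported in the two round caps opposite to the neck. For $a=(a^-,a^+)\in\R^3\times\R^3$ define
\[
Z_a=\chi\,\la a^\pm,\bar\nu\ra\qquad\text{on }\Sigma^\pm_{e,\eps}.
\]
Let $\CX_{e,\eps}$ be the space of functions with $\|w\|_{2,3/2}<\infty$. If $\eps\neq0$, we require in addition that $w$ and its conormal derivative along $\Gamma$ be $L^2(\Gamma)$-orthogonal to the affine functions. These are six linear conditions.

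\begin{theorem}\label{thm:linear}
There are $\eps_1>0$ and $C$ such that for all $|\eps|\le\eps_1$, $w\in\CX_{e,\eps}$ and $a\in\R^6$,
\[
\|w\|_{2,3/2}+|a|\le C\,\|Lw-Z_a\|_{0,-1/2}.
\]
If $\eps\ne0$, the map $(w,a)\mapsto Lw-Z_a$ is an isomorphism from $\CX_{e,\eps}\times\R^6$ onto $C^{0,1/2}(\Sigma_{e,\eps})$.
\end{theorem}

\begin{proof}
By rotational invariance we may fix $e$. If the estimate fails, there are $\eps_n\to0$, possibly equal to zero, and $(w_n,a_n)$ with
\[
\|w_n\|_{2,3/2}+|a_n|=1,\qquad\|Lw_n-Z_{a_n}\|_{0,-1/2}\to0 .
\]
We pass to subsequences without further mention.

\emph{The spheres.} On each punctured sphere $\Sigma^\pm_{e,0}$, the functions $w_n$ converge in $C^2_{\mathrm{loc}}$ to a solution of $Lw=Z_a$ with $|w|\le C\rho^{3/2}$, where $a=\lim a_n$. The singularity is removable. Since $\la a^\pm,\bar\nu\ra$ lies in the kernel of $L$, we get $\int\chi\la a^\pm,\bar\nu\ra^2d\bar\mu=0$, and so $a=0$. Then $w$ is a first spherical harmonic which vanishes together with its gradient at the puncture. Hence $w=0$.

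The Schauder estimates on the balls $B_y$ give
\[
\|w_n\|_{2,3/2}\le C\sup\rho^{-3/2}|w_n|+C\|Lw_n\|_{0,-1/2}.
\]
So there are points $y_n$ at which $\rho^{-3/2}|w_n|$ is bounded below by a positive constant. By the previous step, $\rho_n=\rho(y_n)\to0$. We dilate by $\rho_n^{-1}$, divide $w_n$ by $\rho_n^{3/2}$, and use lemma~\ref{lem:model}(d). There are two cases.

\emph{The plane.} If $\eps_n/\rho_n\to0$, the limit is a nonzero harmonic function on $\R^2\setminus\{0\}$ bounded by $C|y|^{3/2}$. It extends across the origin, is affine by Liouville's theorem, and vanishes at the origin together with its gradient. This is a contradiction.

\emph{The catenoid.} If $\rho_n$ is comparable to $|\eps_n|$, the limit is a nonzero Jacobi field $w$ on a catenoid. In the standard conformal coordinates $(t,\vartheta)$, with waist $\{t=0\}$, it satisfies
\[
w_{tt}+w_{\vartheta\vartheta}+\frac{2}{\cosh^2t}\,w=0,\qquad |w|\le Ce^{3|t|/2}.
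\]
The Fourier modes of order $0$ and $1$ have zero Cauchy data at $t=0$, by the definition of $\CX_{e,\eps}$, so they vanish. A mode of order $k\ge2$ is a linear combination of $(k-\tanh t)e^{kt}$ and $(k+\tanh t)e^{-kt}$, so it vanishes by the growth bound. This is again a contradiction, and the estimate is proved.

For $\eps\neq0$ the surface is closed, and $L\colon C^{2,1/2}\to C^{0,1/2}$ has index zero. Imposing six conditions and adding six unknowns preserves the index. The resulting map is injective by the estimate, and hence bijective.
\end{proof}

\subsection{The nonlinear equation}

\begin{proposition}\label{prop:reduction}
There is $K$ such that the following holds for large $\lambda$. For each $p\in\CP$ there is a pair $(w_p,a_p)\in\CX_{e,\eps}\times\R^6$ with
\begin{equation}\label{eq:reduced}
\CH_p(w_p)=2+Z_{a_p},\qquad \|w_p\|_{2,3/2}+|a_p|\le K\eta .
\end{equation}
The vectors $F^\pm(p)$ associated with $\Sigma(p,w_p)$ by \eqref{eq:force} are continuous on all of $\CP$ and satisfy the expansions of theorem~\ref{thm:position}. For each choice of sign, $F^\pm(p)=0$ if and only if $a_p^\pm=0$.
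\end{proposition}

\begin{proof}
The equation is $Lw-Z_a=-N_p(w)$. By lemma~\ref{lem:expansion} and theorem~\ref{thm:linear}, two solutions for the same $p$ satisfy
\[
\|w_1-w_2\|_{2,3/2}+|a_1-a_2|\le C\big(\eta+\|w_1\|_{2,3/2}+\|w_2\|_{2,3/2}\big)\|w_1-w_2\|_{2,3/2}.
\]
So for large $\lambda$ there is at most one solution in a fixed small ball about zero. This includes the case $\eps=0$. If $\eps\ne0$, the same two results and the contraction mapping principle give a solution of size $O(\eta)$.

Now fix $\lambda$, and let $p_n\to p$ be a sequence for which solutions of size $O(\eta)$ exist. If $\eps\ne0$ at $p$, the model surfaces converge smoothly, together with their waists. If $\eps=0$, they converge locally smoothly to the two punctured spheres. In both cases the weighted bounds and the Arzel\`a--Ascoli theorem give a subsequence of $(w_{p_n},a_{p_n})$ which converges in $C^2_{\mathrm{loc}}\times\R^6$ to a solution for $p$ of size $O(\eta)$. This proves existence for $\eps=0$. By uniqueness, the whole sequence converges.

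On $\Sigma(p,w_p)$ we have $H-2=Z_{a_p}$, which is supported away from the neck. Hence $F^\pm$ is continuous on $\CP$, and the expansions of theorem~\ref{thm:position} extend to $\eps=0$. Finally,
\[
\la F^\pm(p),b\ra=\int_{\Sigma^\pm(p,w_p)}\chi\la a_p^\pm,\bar\nu\ra\,g_\lambda(b,\nu)\dmu ,
\]
where $\bar\nu$ is the normal of the model. As a bilinear form in $a_p^\pm$ and $b$, the right hand side differs by $O(\eta)$ from the positive definite form $\int\chi\la a_p^\pm,\bar\nu\ra\la b,\bar\nu\ra\,d\bar\mu$. This proves the last claim.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $\lambda$ be large.
\begin{enumerate}
\item[(a)] If $\eps\ne0$ and $F^-(p)=F^+(p)=0$, then $\Sigma(p,w_p)$ is a smooth immersed sphere with $H=2$.
\item[(b)] If $\eps=0$ and $F^\pm(p)=0$ for one choice of sign, then the closure of $\Sigma^\pm(p,w_p)$ is a smooth embedded sphere with $H=2$. It is a graph over $S^\pm$ with $C^1$-norm $O(\eta)$.
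\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:reduced} and elliptic regularity. In (b), we have $|\bar\nabla^jw_p|\le C\eta\rho^{3/2-j}$ for $j\le2$. So $w_p$ extends across the puncture to a function in $W^{2,3}\subset C^{1,1/3}$ on the whole sphere, with $C^1$-norm $O(\eta)$. It solves the mean curvature equation almost everywhere. This equation is quasilinear and elliptic with smooth coefficients, so $w_p$ is smooth.
\end{proof}

\section{Existence and uniqueness}\label{sec:existence}

It remains to choose the parameters so that both forces vanish.

\subsection{Existence in the general case}

\begin{proof}[Proof of theorem~\ref{thm:main}]
Let $\lambda$ be large. First fix $e$ and set $\eps=0$. Then
\[
\frac{\lambda}{8\pi m}F^-=\xi+o(1)\qquad\text{on }\{|\xi|\le\tfrac12\}.
\]
By Brouwer's theorem $F^-$ has a zero, and there $\xi=o(1)$. Lemma~\ref{lem:regular}(b) gives a sphere whose dilation by $\lambda$ is $\Sigma_H^0$.

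For the second sphere we regard $\CP$ as a compact oriented six dimensional manifold with corners. Over it we consider the oriented vector bundle with fiber $\R^3\oplus\R\oplus T_eS^2$ at $(\xi,e,\eps)$, and the continuous section
\[
\mathbf F=\Big(\frac{\lambda}{8\pi m}(F^-+F^+),\ \frac{\lambda}{2\pi}\la F^+,e\ra,\ F^+-\la F^+,e\ra e\Big).
\]
Its zeros are exactly the common zeros of $F^-$ and $F^+$. By proposition~\ref{prop:reduction}, its first two components are
\begin{equation}\label{eq:components}
\xi+o(1)\qquad\text{and}\qquad\lambda\eps+o(1).
\end{equation}
We have no information about the direction of the third component, and we need none.

Let $Y$ be a vector field on $S^2$ with exactly two zeros, both nondegenerate of index one, and put $\mathbf F_0=(\xi,\lambda\eps,Y(e))$. At each point of $\partial\CP$ we have $|\xi|=\frac12$ or $|\lambda\eps|=1$. By \eqref{eq:components}, the linear homotopy from $\mathbf F$ to $\mathbf F_0$ therefore has no zero on $\partial\CP$. The algebraic number of zeros of a section is invariant under such homotopies. The section $\mathbf F_0$ has exactly two zeros, and they have the same sign. Hence $\mathbf F$ has a zero $p=(\xi,e,\eps)$. By \eqref{eq:components}, $\xi=o(1)$.

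If $\eps=0$, we apply lemma~\ref{lem:regular}(b) to $\Sigma^+(p,w_p)$. After dilation by $\lambda$ this gives a sphere $\Sigma^1_H$ as in (i).

If $\eps\ne0$, lemma~\ref{lem:regular}(a) shows that $\Sigma(p,w_p)$ is an immersed sphere with $H=2$, and we let $\Sigma^1_H$ be its dilation by $\lambda$. By construction, $\Sigma(p,w_p)$ has Hausdorff distance $o(1)$ from $S_1(0)\cup S_1(2e)$. It is homologous in $\R^3\setminus\{0\}$ to the sum of these two spheres, and the second one is null-homologous. Its area is $8\pi+o(1)$, so $\int H^2\dmu=32\pi+o(1)$. Since $|G|\le C\eta$, formula \eqref{eq:gauss} then gives $\int|\Ac|^2\dmu=8\pi+o(1)$. Both integrals are scale invariant, so (ii) holds.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:rigid}]
Suppose that $M$ is not isometric to $\R^3$. By the positive mass theorem (see \cite{SY} and \cite[Theorem 6.3]{Bartnik}) we have $m>0$. In particular, the curvature is nonzero at some point $q\in M$.

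We claim that $\Sigma^0_H$ and $\Sigma^1_H$ are not congruent for small $H$. In case (ii) their areas differ. In case (i) both are embedded, and each bounds a unique compact region, because $M$ has one end. The region bounded by $\Sigma_H^0$ contains $q$. On the region bounded by $\Sigma_H^1$, the curvature tends to zero uniformly as $H\to0$. So no isometry maps one region to the other.
\end{proof}

\subsection{Existence and uniqueness in Schwarzschild}

We use Brendle's theorem \cite{Brendle} in the following form: every closed, connected, embedded surface of constant mean curvature in the Schwarzschild manifold $\{|x|>m/2\}$ with $m>0$ is a centered coordinate sphere. In this subsection, geometric quantities refer to the Schwarzschild metric $g$.

\begin{proof}[Proof of theorem~\ref{thm:schwarzschild}]
(a) Alternative (i) of theorem~\ref{thm:main} gives an embedded sphere which is not centered, contradicting Brendle's theorem. So (ii) holds. The sphere $\Sigma_H^1$ is not centered either, so it cannot be embedded.

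(b) Suppose first that $\int|\Ac|^2\dmu<8\pi$. This integral is conformally invariant. By \eqref{eq:gauss} for the Euclidean metric,
\[
\int_\Sigma\bar H^2\,d\bar\mu=16\pi+2\int_\Sigma|\Ac|^2\dmu<32\pi .
\]
By the inequality of Li and Yau \cite{LY}, a closed immersed surface in $\R^3$ with $\int\bar H^2d\bar\mu<32\pi$ is embedded. So Brendle's theorem applies.

Now suppose that $\Sigma$ is stable. We use a nodal domain argument in the style of Ros and Vergasta \cite{RV}. Let $J=-\Delta-|A|^2-\Rc(\nu,\nu)$, with quadratic form $Q$. Stability means that $Q\ge0$ on functions with mean value zero.

A nonzero solution $f$ of $Jf=0$ has at most two nodal domains. Indeed, if it had three, some nontrivial combination $v$ of its restrictions to two of them would have mean value zero and $Q(v)=0$. Then $v$ minimizes $Q$ among functions with mean value zero, so $Jv$ is constant. Since $v$ vanishes on the third domain, $Jv=0$, and unique continuation gives $v=0$. This is a contradiction.

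For each $b\in\R^3$ the field $b\times x$ is a Killing field, so $f_b=g(b\times x,\nu)$ solves $Jf_b=0$. Choose a point of $\Sigma$ at which $|x|$ is maximal, and let $a$ be its position vector. At this point $a\times x=0$ and the normal is parallel to $a$, so $f_a$ vanishes there together with its gradient. If $f_a\not\equiv0$, at least two nodal curves cross at this point \cite{Cheng}. On a sphere this produces at least three nodal domains. Hence $f_a\equiv0$.

Thus $a\times x$ is tangent to $\Sigma$ and induces a Killing field on it. The zeros of this field are the points on the axis $\R a$. Each has index one, so there are exactly two. Therefore $\Sigma$ is generated by rotating a curve $\gamma\colon[0,\ell]\to\R^3$ in a half-plane, which meets the axis only at its endpoints.

For a nonzero $b\perp a$ and a suitable rotation angle $\vartheta$, we have $f_b=j(t)\sin\vartheta$, where $j$ is a positive multiple of $\frac{d}{dt}|\gamma|^2$. If $j\equiv0$, then $\Sigma$ is a centered sphere. Suppose that $j\not\equiv0$. By unique continuation, a zero of $j$ in $(0,\ell)$ would give $f_b$ at least four nodal domains. So $|\gamma|$ is strictly monotone. Then $\Sigma$ is embedded and not centered, which contradicts Brendle's theorem.
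\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} U.~Abresch and H.~Rosenberg. A Hopf differential for constant mean curvature surfaces in $S^2\times\R$ and $H^2\times\R$. \emph{Acta Math.} 193 (2004), 141--174.

\bibitem{AS} H.~Alencar and G.~Silva Neto. Hopf type theorems for surfaces in the de Sitter--Schwarzschild and Reissner--Nordstrom manifolds. arXiv preprint.

\bibitem{Bartnik} R.~Bartnik. The mass of an asymptotically flat manifold. \emph{Comm. Pure Appl. Math.} 39 (1986), 661--693.

\bibitem{Brendle} S.~Brendle. Constant mean curvature surfaces in warped product manifolds. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 117 (2013), 247--269.

\bibitem{BE} S.~Brendle and M.~Eichmair. Large outlying stable constant mean curvature spheres in initial data sets. \emph{Invent. Math.} 197 (2014), 663--682.

\bibitem{BM} A.~Butscher and R.~Mazzeo. CMC hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 11 (2012), 653--706.

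\bibitem{CS} A.~Carlotto and R.~Schoen. Localizing solutions of the Einstein constraint equations. \emph{Invent. Math.} 205 (2016), 559--615.

\bibitem{Cheng} S.-Y.~Cheng. Eigenfunctions and nodal sets. \emph{Comment. Math. Helv.} 51 (1976), 43--55.

\bibitem{CE} O.~Chodosh and M.~Eichmair. Global uniqueness of large stable CMC spheres in asymptotically flat Riemannian three-manifolds. \emph{Duke Math. J.} 171 (2022), 1--31.

\bibitem{EK} M.~Eichmair and T.~Koerber. Foliations of asymptotically flat manifolds by stable constant mean curvature spheres. arXiv:2201.12081.

\bibitem{Herzlich} M.~Herzlich. Computing asymptotic invariants with the Ricci tensor on asymptotically flat and asymptotically hyperbolic manifolds. \emph{Ann. Henri Poincar\'e} 17 (2016), 3605--3617.

\bibitem{Hopf} H.~Hopf. \"Uber Fl\"achen mit einer Relation zwischen den Hauptkr\"ummungen. \emph{Math. Nachr.} 4 (1951), 232--249.

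\bibitem{HY} G.~Huisken and S.-T.~Yau. Definition of center of mass for isolated physical systems and unique foliations by stable spheres with constant mean curvature. \emph{Invent. Math.} 124 (1996), 281--311.

\bibitem{Kap} N.~Kapouleas. Complete constant mean curvature surfaces in Euclidean three-space. \emph{Ann. of Math.} 131 (1990), 239--330.

\bibitem{KKS} N.~Korevaar, R.~Kusner and B.~Solomon. The structure of complete embedded surfaces with constant mean curvature. \emph{J. Differential Geom.} 30 (1989), 465--503.

\bibitem{LMS} T.~Lamm, J.~Metzger and F.~Schulze. Foliations of asymptotically flat manifolds by surfaces of Willmore type. \emph{Math. Ann.} 350 (2011), 1--78.

\bibitem{LY} P.~Li and S.-T.~Yau. A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces. \emph{Invent. Math.} 69 (1982), 269--291.

\bibitem{Ma} S.~Ma. Unstable CMC spheres and outlying CMC spheres in AF 3-manifolds. arXiv preprint.

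\bibitem{MPP} R.~Mazzeo, F.~Pacard and D.~Pollack. Connected sums of constant mean curvature surfaces in Euclidean 3 space. \emph{J. Reine Angew. Math.} 536 (2001), 115--165.

\bibitem{MMPR} W.~H.~Meeks III, P.~Mira, J.~P\'erez and A.~Ros. Constant mean curvature spheres in homogeneous three-manifolds. \emph{Invent. Math.} 224 (2021), 147--244.

\bibitem{MT} P.~Miao and L.-F.~Tam. Evaluation of the ADM mass and center of mass via the Ricci tensor. \emph{Proc. Amer. Math. Soc.} 144 (2016), 753--761.

\bibitem{Nerz} C.~Nerz. Foliations by stable spheres with constant mean curvature for isolated systems without asymptotic symmetry. \emph{Calc. Var. Partial Differential Equations} 54 (2015), 1911--1946.

\bibitem{QT} J.~Qing and G.~Tian. On the uniqueness of the foliation of spheres of constant mean curvature in asymptotically flat 3-manifolds. \emph{J. Amer. Math. Soc.} 20 (2007), 1091--1110.

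\bibitem{RV} A.~Ros and E.~Vergasta. Stability for hypersurfaces of constant mean curvature with free boundary. \emph{Geom. Dedicata} 56 (1995), 19--33.

\bibitem{SY} R.~Schoen and S.-T.~Yau. On the proof of the positive mass conjecture in general relativity. \emph{Comm. Math. Phys.} 65 (1979), 45--76.

\end{thebibliography}

\end{document}
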